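\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\ALG}{\operatorname{ALG}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\net}{\mathrm{net}}
\newcommand{\far}{\mathrm{far}}
\setlist{itemsep=3pt,topsep=5pt}
\title{Online Transportation via Random Prices\\ on Shifted Blocks of Scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-2em}
\begin{abstract}
In the Online Transportation problem, each arriving request must be sent at once, and for good, to one of $m$ capacitated facilities in a metric space, with the aim of keeping the total distance small. Deterministic algorithms cannot have a competitive ratio below $2m-1$. Jeang recently obtained about $5.64m$, and Arndt, Moseley, Pruhs, and Uetz have since announced the optimal deterministic ratio. For randomized algorithms the best known ratio is $O(\log^2m)$. That bound has stood since 2007 even for unit capacities, the Online Metric Matching problem.

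We give a randomized algorithm with competitive ratio $O(\log^{3/2}m)$ for every metric and all capacities. A variant has ratio $O(\log m\cdot\log 2\Lambda)$, where $\Lambda$ is the aspect ratio of the facilities. We also give a \emph{deterministic} algorithm with ratio $O(\log^{3/2}m)$ up to an additive term that depends on neither the capacities nor the requests. The method is to maintain optimal assignments under random facility prices and to count long moves by differentiating marginal costs with respect to those prices. Prices also give a short proof of the strict deterministic bound $2m-1$. A gap to the randomized lower bound $\Omega(\log m)$ remains.
\end{abstract}

\section{Introduction}

A service that hands out a limited stock of parking spaces must answer each driver before it knows who comes next. A space given away now may force a later driver to travel far, and that driver may in turn use up a space needed by a third. Online transportation asks how much this lack of foresight must cost.

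Let $(X,d)$ be a metric space and $G\subseteq X$ a set of $m\ge2$ distinct points, called garages. Garage $v$ has a positive integer capacity $c(v)$, and $c(R)=\sum_{v\in R}c(v)$ for $R\subseteq G$. The garages and capacities are known in advance. Requests $x_1,\dots,x_N\in X$, with $N\le c(G)$, are revealed in order. Request $x_t$ must be assigned to a garage $y_t$ with a free space before the next one is revealed, and the assignment is final.

Write $\ALG=\sum_td(x_t,y_t)$, and let $\OPT$ be the least cost of any assignment that respects the capacities. An algorithm has competitive ratio $\alpha$ if $\E[\ALG]\le\alpha\OPT$ on every input. The input is fixed before the algorithm makes its random choices; that is, the adversary is oblivious. Ratios carry no additive term unless we say so.

\subsection{Progress on the problem}

For unit capacities, the best deterministic ratio is $2m-1$ \cite{kp93,kmv94}, and Kalyanasundaram and Pruhs \cite{kp98} conjectured the same value for general capacities. Harada and Itoh \cite{hi25} proved $8m-5$, and Arndt, Moseley, Pruhs, and Uetz \cite{ampu26} proved $8m-7$. Seth, Das, and Raghvendra \cite{sdr26} lowered the leading coefficient to about $6.66$, and Jeang \cite{j26} lowered it to about $5.64$. A subsequent revision \cite{ampu26b} of \cite{ampu26} announces the optimal deterministic ratio in its title. We have not seen its proof, but we take it to settle the conjecture, and we claim no priority for the proof of $2m-1$ included here.

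To go below $2m-1$, one needs randomization or an additive term. For unit capacities, Meyerson, Nanavati, and Poplawski \cite{mnp06} gave a randomized $O(\log^3m)$-competitive algorithm. Bansal, Buchbinder, Gupta, and Naor \cite{bbgn14} improved this to $O(\log^2m)$ in 2007, and Kalyanasundaram, Pruhs, and Stein \cite{kps23} extended that bound to general capacities. The known lower bound is $\Omega(\log m)$. A December 2026 paper \cite{bgj26} still lists $O(\log^2m)$ as the best upper bound for unit capacities.

Our main result lowers the exponent from $2$ to $3/2$, for all capacities. The improvement is asymptotic: our constants are large and have not been optimized. We do not reach $O(\log m)$, although we come within a factor $O(\log\log m)$ of it when the aspect ratio is polylogarithmic in $m$.

\begin{center}
\small
\begin{tabular}{@{}lll@{}}
\toprule
Algorithm or analysis & Type & Guarantee\\
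\midrule
Harada--Itoh \cite{hi25} & deterministic & $8m-5$\\
Arndt--Moseley--Pruhs--Uetz \cite{ampu26} & deterministic & $8m-7$\\
Seth--Das--Raghvendra \cite{sdr26} & deterministic & $\approx6.66m-2.89$\\
Jeang \cite{j26} & deterministic & $\approx5.64m-4.64$\\
Theorem~\ref{thm:strict}; see \cite{ampu26b} & deterministic & $2m-1$\\
Bansal et al.\ \cite{bbgn14}, Kalyanasundaram et al.\ \cite{kps23} & randomized & $O(\log^2m)$\\
\midrule
Theorem~\ref{thm:main} & randomized & $O(\log^{3/2}m)$\\
Theorem~\ref{thm:additive} & deterministic & $O(\log^{3/2}m)$, additive term\\
\bottomrule
\end{tabular}
\end{center}

Section~\ref{sec:overview} gives the ideas, Section~\ref{sec:description} the randomized algorithm, and Section~\ref{sec:analysis} the theorems and their proofs.

\subsection{Related work}

The algorithms of \cite{mnp06,bbgn14} lose one logarithm by embedding the metric in a random tree \cite{b96,frt04}, and at least one more on the tree. Gupta and Lewi \cite{gl12} avoid the second loss for the line and for doubling metrics, where they obtain $O(\log m)$.

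Several of our ingredients come from earlier work. Following the occupancies of an optimal assignment is the Permutation algorithm \cite{kp93,kmv94}. Stabilizing an optimizer with one random perturbation is the idea of follow-the-perturbed-leader \cite{kv05}. Our cells are a variant of the exponentially shifted clusters of Miller, Peng, and Xu \cite{mpx13}. Telescoping logarithms of ball sizes follows \cite{ckr05,frt04}, and truncated exponentials tuned to local growth appear in \cite{abn11}. Virtual cars that evict one another are taken from \cite{ampu26}, and random reassignment with precedence for lower levels from \cite{bbgn14}. Like \cite{j26}, we shift a grid of scales by a phase. The proof of Theorem~\ref{thm:strict} follows the extended-cost analysis of the work function algorithm \cite{kp95}. The new steps are the crossing bound of Lemma~\ref{lem:cross} and its use on blocks of scales.

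\section{Proof Overview}
\label{sec:overview}

\subsection{Why prices count long moves: a derivative argument}

Suppose that requests arrive at garages. Give each garage a price $\theta(v)$, and add $\theta(v)-\theta(x)$ to the cost of assigning $x$ to $v$. Maintain a cheapest assignment for the modified costs. When request $t$ arrives, the occupancy grows at a single garage $v_t$, and the optimal value grows by some amount $F_t$. If all modified costs are nonnegative, then $F_t\ge0$, and the $F_t$ sum to the final optimal value.

The marginal cost $F_t$ can be tiny even when $v_t$ is far from $x_t$. Its derivative is more informative. Raise all prices in a set $C$ containing $x_t$ at unit speed. Then $F_t$ falls at unit speed if $v_t\notin C$, and is constant if $v_t\in C$. If the price level of $C$ is random and has a slowly varying density, integration by parts bounds the probability of leaving $C$ in terms of $\E[F_t]$. The total number of such moves is then controlled by the final optimal value.

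\subsection{Terminology: origins, cells, blocks, and labels}

\begin{description}[leftmargin=0pt]
\item[Origin.] The origin $g_t$ of request $t$ is a garage nearest to $x_t$. The randomized algorithm looks only at origins.
\item[Cell.] At each scale $j\in\Z$, random offsets define both a price function and a partition of $G$ into cells of diameter $O(2^j)$.
\item[Block and phase.] A block is a run of $B$ consecutive scales. A random phase decides where the blocks begin.
\item[Region.] The cells at the lowest scales of the blocks generate a chain of nested partitions. Their parts are called regions.
\item[Label.] Each request receives a region as its label. Its virtual car parks only inside that region.
\end{description}

\subsection{Algorithm overview and the main proof ideas}

Each request is handled in three steps.
\begin{enumerate}
\item \textbf{Descend through the blocks.} Each block maintains a cheapest assignment under its own prices. It either labels the request or hands it to the next block down.
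\item \textbf{Park a virtual car.} The car tries the garages of its label in random order. Cars with finer labels take precedence.
\item \textbf{Commit.} The real request goes to the garage whose virtual occupancy grew.
\end{enumerate}

The optimal values of all the blocks add up to $O(\log m)\OPT$ in expectation. There are two further losses. The derivative argument charges the value of a block once for each of its scales, which loses a factor $B$. Random search inside a label loses a factor $\log m$, as in \cite{bbgn14}, but labels arise only at block boundaries. A given scale is a boundary with probability $1/B$, so this loss averages to $(\log m)/B$. The ratio is $O(\log m)\cdot(B+(\log m)/B)$, and we take $B\approx\sqrt{\log m}$.

\section{Algorithm Description}
\label{sec:description}

Rescale so that the least distance between two garages is $1$, and let $\Lambda=\diam(G)$ be the aspect ratio. Put
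\[
\ell=1+\ln m,\qquad B=\lceil\sqrt\ell\,\rceil,
\]
and write $s^+=\max\{s,0\}$. All ties are broken by fixed rules. All random choices are independent.

\subsection{Cells and prices at one scale}

Fix $j\in\Z$. Let $\rho_j$ be the shortest-path pseudometric on $G$ in which the edge $\{u,v\}$ has length $(2^{-j}d(u,v)-1/m)^+$. A simple path has fewer than $m$ edges, so
\begin{equation}
2^{-j}d-1\le\rho_j\le2^{-j}d,\qquad\text{and}\qquad\rho_j(x,y)=0\ \text{ if }d(x,y)\le2^j/m.
\label{eq:rho}
\end{equation}
Let $b(v,r)$ be the number of garages at $\rho_j$-distance at most $r$ from $v$. We omit $j$ from the symbols $b,w,H,q,z$.

Scan the garages in nonincreasing order of $b(\cdot,1)$. Declare a garage a \emph{center} if its $\rho_j$-distance from every earlier center exceeds $2$. For a center $u$ and a garage $v$, define
\begin{gather*}
w_u=\frac{b(u,1)}{b(u,35)},\qquad
H(v)=1+2\int_{1/2}^1\ln\frac{b(v,37+r)}{b(v,r)}\,dr,\\
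q(u,v)=H(v)\min\bigl\{1,(\rho_j(u,v)-2)^+\bigr\}.
\end{gather*}
Note that $1\le H(v)\le\ell$. Each center draws an offset $z_u\in[0,\ln(1+1/w_u)]$ with $\Pr(z_u\le s)=w_u(e^s-1)$. On this interval its density is
\begin{equation}
f_u(s)=w_ue^s=\Pr(z_u\le s)+w_u.
\label{eq:density}
\end{equation}
The price of $v$ at scale $j$ is
\[
p_j(v)=\min_u\bigl(z_u+q(u,v)\bigr),
\]
and $v$ belongs to the \emph{cell} $C_u$ of the center attaining the minimum. Finally, set
\[
\gamma_j(x,y)=\max_u|q(u,x)-q(u,y)|.
\]
This quantity does not depend on the offsets.

\subsection{The phase and the blocks}

Choose a phase $\sigma$ uniformly from $\{0,\dots,B-1\}$. Cut $\Z$ into blocks $\{a,\dots,a+B-1\}$ with $a\equiv\sigma\pmod B$. Give the scale $j=a+i$ the weight
\[
T_j=\tau_i2^j,\qquad\text{where}\quad\tau_i=\frac{1+B\,2^{-i/3}}{1+B\,2^{-(B-1-i)/3}}\quad(0\le i<B).
\]
Thus $\tau_i$ is of order $B$ at the bottom of a block and of order $1/B$ at the top. Only the blocks meeting $\{-3,\dots,\lceil\log_2\Lambda\rceil\}$ are used. Call them $J_1,\dots,J_K$ in increasing order, and write $J_k=\{a_k,\dots,e_k\}$.

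Let $\cP_K=\{G\}$. For $k=K,\dots,1$, let $\cP_{k-1}$ be the common refinement of $\cP_k$ and the cells at scale $a_k$. The parts of $\cP_k$ are the \emph{regions of rank $k$}, and $\cP_k(v)$ is the one containing $v$.

For block $k$, define
\[
\theta_k(v)=\sum_{j\in J_k}T_jp_j(v),\qquad
\Gamma_k(x,v)=\sum_{j\in J_k}T_j\gamma_j(x,v),\qquad
\Pi_k=\ell\sum_{j\in J_k}T_j.
\]
Block $k$ has a separate assignment problem for each region of rank $k$. The destinations are the garages of the region, with their full capacities, and an \emph{overflow} destination $\bot$ of unlimited capacity. For an origin $x$ and a garage $v$ in the region, the costs are
\begin{equation}
\kappa_k(x,v)=\Gamma_k(x,v)+\theta_k(v)-\theta_k(x),\qquad
\kappa_k(x,\bot)=2\Pi_k-\theta_k(x).
\label{eq:kappa}
\end{equation}

\subsection{The virtual algorithm and actual assignments}

Each block maintains a minimum-cost assignment of the origins it has received. When it receives $g_t$, it updates the assignment so that the occupancy grows by one at a single destination $v_t$ and is unchanged elsewhere. Lemma~\ref{lem:exchange} shows how to do this.

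Request $t$ is first given to block $K$. When block $k$ receives it, the block computes $v_t$ and applies the first rule that fits.
\begin{enumerate}
\item If $v_t=\bot$, the request gets the label $R_t=\cP_k(g_t)$, of rank $k$.
\item If $v_t\notin\cP_{k-1}(g_t)$, or if $k=1$, it gets the label $R_t=\cP_{k-1}(v_t)$, of rank $k-1$.
\item Otherwise the request, still with origin $g_t$, is given to block $k-1$.
\end{enumerate}

The request now becomes a virtual car, which starts at $g_t$ and draws a uniformly random list of the garages in $R_t$. The list is never redrawn. The virtual configuration is defined as follows. Sort the cars present by increasing rank, and by arrival time within a rank. In this order, each car takes the first garage on its list that still has a free space. By Lemma~\ref{lem:cars}, adding car $t$ raises the virtual occupancy at exactly one garage $y_t$. The real request $x_t$ is assigned to $y_t$.

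\section{Algorithm Analysis}
\label{sec:analysis}

\subsection{The main guarantees}

All implied constants below are absolute. Each theorem holds for every metric space and all capacities.

\begin{theorem}\label{thm:main}
The randomized algorithm of Section~\ref{sec:description} satisfies
\[
\E[\ALG]\le O(\log^{3/2}m)\,\OPT.
\]
With the single block $\{-3,\dots,\lceil\log_2\Lambda\rceil\}$ and the weights $T_j=2^j$, it satisfies $\E[\ALG]\le O(\log m\cdot\log2\Lambda)\,\OPT$.
\end{theorem}

\begin{theorem}\label{thm:additive}
There is a deterministic online algorithm with
\[
\ALG\le O(\log^{3/2}m)\,\OPT+2m^3\diam(G).
\]
\end{theorem}

\begin{theorem}\label{thm:strict}
There is a deterministic online algorithm with $\ALG\le(2m-1)\OPT$.
\end{theorem}

Throughout, $h_t$ is the garage of request $t$ in a fixed optimal assignment. Since $d(x_t,g_t)\le d(x_t,h_t)$,
\begin{equation}
\sum_td(x_t,g_t)\le\OPT,\qquad\sum_td(g_t,h_t)\le2\OPT.
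\label{eq:origins}
\end{equation}

\subsection{Properties of the preprocessing}

\begin{lemma}[One scale]\label{lem:scale}
Fix a scale $j$ and garages $x,y$. Statements (a)--(c) hold for all values of the offsets.
\begin{enumerate}[label=(\alph*)]
\item $0\le p_j(x)\le\ell$ and $|p_j(x)-p_j(y)|\le\gamma_j(x,y)$.
\item If $x\in C_u$, then $\rho_j(u,x)<3$. Every cell has diameter at most $7\cdot2^j$ in the metric $d$.
\item The centers $u$ with $\rho_j(u,x)\le17$ satisfy $\sum_uw_u\le1$.
\item The probability that $x$ and $y$ lie in different cells is at most $4\gamma_j(x,y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The scan provides a center $u$ with $\rho_j(u,x)\le2$ and $b(u,1)\ge b(x,1)$. For this center, $q(u,x)=0$ and $b(u,35)\le b(x,37)$. Hence
\[
p_j(x)\le z_u\le\ln\frac2{w_u}\le\ln2+\ln\frac{b(x,37)}{b(x,1)}<H(x)\le\ell.
\]
The rest of (a) is immediate from the definitions. A center $u'$ with $\rho_j(u',x)\ge3$ has $q(u',x)=H(x)$, so it cannot attain the minimum. Together with \eqref{eq:rho}, this gives (b).

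For the centers in (c), the balls of radius $1$ are disjoint and lie in the ball of radius $18$ about $x$. Each of their balls of radius $35$ contains that ball. So $\sum_uw_u\le\sum_ub(u,1)/b(x,18)\le1$.

For (d), we may assume there are at least two centers. Write $\gamma=\gamma_j(x,y)$. Fix a center $u$, condition on the other offsets, and put
\[
s=\min_{u'\ne u}\bigl(z_{u'}+q(u',x)\bigr)-q(u,x).
\]
Up to a null event, $x\in C_u$ exactly when $z_u\le s$. If $z_u<s-2\gamma$, then $y\in C_u$ too. By \eqref{eq:density}, the interval $[s-2\gamma,s]$ has probability at most $2\gamma(\Pr(z_u\le s)+w_u)$. Removing the conditioning,
\[
\Pr(x\in C_u,\ y\notin C_u)\le2\gamma\bigl(\Pr(x\in C_u)+w_u\bigr).
\]
Sum over the centers with $\rho_j(u,x)<3$ and apply (b) and (c).
\end{proof}

\begin{lemma}[Summing over scales]\label{lem:sum}
For all garages $x,y$, we have $\sum_{j\in\Z}2^j\gamma_j(x,y)\le34\,\ell\,d(x,y)$.
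\end{lemma}
\begin{proof}
Let $D=d(x,y)$. Since $\gamma_j\le\ell$, the scales with $2^j<4D$ contribute at most $8\ell D$. If $2^j\ge mD$, then $\rho_j(x,y)=0$ and so $\gamma_j(x,y)=0$. At most $\log_2m$ scales remain.

Fix one of them. Put $\delta=\rho_j(x,y)\le2^{-j}D\le1/4$ and $\lambda_j=\ln\bigl(b(x,39)/b(x,1/4)\bigr)$. For $r\ge1/2$,
\[
b(x,r-\delta)\le b(y,r)\le b(x,r+\delta).
\]
Shifting the argument of a nondecreasing function $\varphi$ by $\pm\delta$ changes its integral over $[r_1,r_2]$ by at most $\delta(\varphi(r_2+\delta)-\varphi(r_1-\delta))$. Applying this to $\ln b(x,\cdot)$ on $[1/2,1]$ and on $[37.5,38]$ gives $|H(x)-H(y)|\le2\delta\lambda_j$. Also $H(x)\le1+\lambda_j$. The second factor of $q(u,\cdot)$ lies in $[0,1]$ and differs by at most $\delta$ between $x$ and $y$. Therefore
\[
2^j\gamma_j(x,y)\le2^j\delta(1+3\lambda_j)\le D(1+3\lambda_j).
\]
Let $\nu(r)$ count the garages at $d$-distance at most $r$ from $x$. By \eqref{eq:rho}, $\lambda_j\le\ln\nu(2^{j+6})-\ln\nu(2^{j-2})$. These bounds telescope to at most $8\ln m$. The total is at most $D(8\ell+\log_2m+24\ln m)\le34\ell D$.
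\end{proof}

We record some consequences for the blocks. From $i$ to $i+1$, the numerator and denominator of $\tau_i$ each change by a factor of at most $2^{1/3}$. So $T_{j+1}\ge2^{1/3}T_j$ within a block. Since $\sum_{i\ge0}2^{-i/3}<5$, for $j\in J_k$ we get
\begin{equation}
\sum_{i=j}^{e_k}\frac1{T_i}\le\frac5{T_j},\qquad
\ell\,T_{e_k}\le\Pi_k\le5\ell\,T_{e_k}.
\label{eq:geometric}
\end{equation}
Moreover $\tau_{B-1-i}=1/\tau_i$, and $B\,2^{-(B-1)/3}\le2$ for every positive integer $B$. Hence
\begin{equation}
\sum_{i=0}^{B-1}\tau_i=\sum_{i=0}^{B-1}\frac1{\tau_i}\le6B,\qquad
\tau_0=\frac1{\tau_{B-1}}\ge\frac B3.
\label{eq:tau}
\end{equation}
By Lemma~\ref{lem:scale}(b) and the choice of the top block, regions of rank $k\ge1$ have diameter at most $7\cdot2^{e_k+1}$. Regions of rank $k-1$ have diameter at most $7\cdot2^{a_k}$. Since $a_1\le-3$, regions of rank $0$ are single garages. Finally, Lemma~\ref{lem:scale}(a) gives
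\begin{equation}
0\le\kappa_k(x,v)\le2\Gamma_k(x,v),\qquad\Pi_k\le\kappa_k(x,\bot)\le2\Pi_k.
\label{eq:costs}
\end{equation}

\subsection{Exchanges, feasibility, and the swapping bound}

The first lemma is the usual augmenting-path exchange. All assignments in it respect the capacities.

\begin{lemma}[Exchange]\label{lem:exchange}
Let $A$ assign requests $1,\dots,t-1$, and let $A'$ assign requests $1,\dots,t$. Their request--destination pairs can be regrouped into an assignment $\tilde A$ of $1,\dots,t$ and an assignment $\tilde A'$ of $1,\dots,t-1$, such that $\tilde A$ has the occupancies of $A$ plus one unit at a single destination. If $A$ and $A'$ have minimum cost, so does $\tilde A$.
\end{lemma}
\begin{proof}
For each $s<t$, draw an arc from $A(s)$ to $A'(s)$. Start at $A'(t)$ and follow unused arcs until this is impossible, ending at $v$. Counting the start, the trail reaches $v$ once more than it leaves, and it uses every arc out of $v$. So $A'$ sends more requests to $v$ than $A$ does, and $A$ has a free space at $v$.

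Swap the two destinations of every request on the trail, and transfer the pair of request $t$ from $A'$ to $A$. This adds one unit at $v$ to $A$ and removes one unit at $v$ from $A'$. The sum of the two costs is unchanged. If $A$ is optimal, then $\tilde A'$ costs at least as much as $A$, so $\tilde A$ costs at most as much as $A'$.
\end{proof}

The labels satisfy the following condition:
\begin{equation}
\text{each region $R$ of rank $k$ contains the labels of at most $c(R)$ cars of rank at most $k$.}
\label{eq:hall}
\end{equation}
For $k=K$ this follows from $N\le c(G)$. For $k<K$, each such request was received by block $k+1$, which either gave it the label $R$ or passed it down with its origin in $R$. In both cases the request raised the occupancy of that block at a garage of $R$. This can happen at most $c(R)$ times.

Define the \emph{label cost} of request $t$ by $L_t=d(g_t,R_t)+\ell\diam(R_t)$.

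\begin{lemma}[Feasibility and cost]\label{lem:cars}
Assume \eqref{eq:hall}. For any choice of lists, every virtual car finds a space and the actual assignment is feasible. Moreover $\sum_td(g_t,y_t)\le V$, where $V$ is the total distance traveled by virtual cars. With random lists, $\E[V]\le\sum_t\E[L_t]$.
\end{lemma}
\begin{proof}
Consider a car with label $R$ of rank $k$. A car that precedes it and parks in $R$ has rank at most $k$. As the partitions are nested, its label lies inside $R$. By \eqref{eq:hall} there are fewer than $c(R)$ such cars, so a space is left.

Compare the configurations before and after car $t$ is added, scanning the cars in sorted order. The cars before $t$ are unaffected. Once car $t$ has parked, the new occupancies exceed the old by one unit at some garage $v$. Each later car keeps its garage, unless that garage is $v$ and is now full. In that case it moves from $v$ to a later garage $v'$ on its list, and the extra unit is now at $v'$. The moves therefore form a walk from $g_t$ to the single garage $y_t$ whose occupancy grows. Actual and virtual occupancies agree by induction, and the triangle inequality gives $\sum_td(g_t,y_t)\le V$.

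The same comparison shows that, over time, the garages of $R_t$ left open by the cars preceding $t$ form a chain $Z_1\supseteq Z_2\supseteq\cdots$ of nonempty sets. This chain is independent of the list of car $t$. Given the chain, the car moves at its $i$th step with probability
\[
1-\frac{|Z_{i+1}|}{|Z_i|}\le\ln\frac{|Z_i|}{|Z_{i+1}|}.
\]
So it makes at most $\ln m$ such moves in expectation, each of length at most $\diam(R_t)$. Its first trip has length at most $d(g_t,R_t)+\diam(R_t)$.
\end{proof}

\subsection{Crossing counts at each scale}
\label{sec:cross}

Fix a block $k$, and condition on the phase and on the offsets of all higher blocks. This fixes $\cP_k$ and the sequence of requests that block $k$ receives. In this subsection and the next, expectations are over the offsets of block $k$. Define
\begin{equation}
\Psi_k=\sum_{t=1}^N\Bigl(\Gamma_k(g_t,h_t)+\Pi_k\,\one[h_t\notin\cP_k(g_t)]\Bigr).
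\label{eq:psi}
\end{equation}
Under the conditioning, $\Psi_k$ is a constant.

The \emph{reference assignment} sends a received request $t$ to $h_t$ if $h_t\in\cP_k(g_t)$, and to overflow otherwise. For the analysis only, append one dummy request at $v$ for each space of garage $v$ that the reference assignment leaves empty. The reference assignment sends that dummy to $v$, at cost zero. Let the block process the dummies after all real requests. The extended sequence has at least $c(G)$ requests. For the rest of this subsection, $t$ indexes the extended sequence.

Let $W_t$ be the minimum cost \eqref{eq:kappa} of assigning its first $t$ requests, summed over the regions, and let $F_t=W_t-W_{t-1}$. By \eqref{eq:costs}, costs are nonnegative, the reference assignment costs at most $2\Psi_k$, and each overflow costs at least $\Pi_k$. So, for all offsets,
\begin{equation}
F_t\ge0,\qquad\sum_tF_t\le2\Psi_k,\qquad|\{t:v_t=\bot\}|\le\frac{2\Psi_k}{\Pi_k}.
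\label{eq:budget}
\end{equation}
For $j\in J_k$, let $n_j$ be the expected number of steps at which $v_t$ lies outside the scale-$j$ cell of $g_t$. Overflow destinations belong to no cell.

\begin{lemma}[Crossing bound]\label{lem:cross}
For every $j\in J_k$, we have $n_j\le50\,\Psi_k/T_j$.
\end{lemma}
\begin{proof}
Write $T=T_j$ and set $n_{e_k+1}=0$. By \eqref{eq:geometric}, it suffices to prove
\begin{equation}
n_j\le\frac{10\,\Psi_k}{T}+n_{j+1}.
\label{eq:recursion}
\end{equation}
For a center $u$ at scale $j$, call step $t$ \emph{near} if $\rho_j(u,g_t)\le17$. Every step with $g_t\in C_u$ is near. Define
\begin{align*}
\out_u&=|\{t:g_t\in C_u,\ v_t\notin C_u\}|,&
\net_u&=|\{t:g_t\in C_u\}|-|\{t:v_t\in C_u\}|,\\
\far_u&=|\{t\text{ not near}:v_t\in C_u\}|,&
\Phi_u&=\sum_{t\text{ near}}F_t.
\end{align*}

\emph{Step 1: the derivative.} Fix all offsets except $z=z_u\in[0,\bar z]$, where $\bar z=\ln(1+1/w_u)$, and regard everything as a function of $z$. The price $p_j(v)$ is continuous and piecewise linear, with slope $\one[v\in C_u]$. The terms $\Gamma_k$ and $\Pi_k$ do not depend on $z$. So the cost of any fixed assignment is continuous and piecewise linear. Its slope is $T$ times the number of its destinations in $C_u$, minus $T$ times the number of its origins in $C_u$.

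The value $W_t$ is the minimum of finitely many such functions. Except at finitely many $z$, its slope equals the slope of every minimizer. The assignment maintained after $t$ steps is a minimizer, and its destinations are $v_1,\dots,v_t$ as a multiset. Hence, except at finitely many $z$,
\begin{equation}
F_t'(z)=T\bigl(\one[v_t\in C_u]-\one[g_t\in C_u]\bigr).
\label{eq:derivative}
\end{equation}

\emph{Step 2: integration by parts.} The values of $z$ for which $g_t\in C_u$ form an initial interval of $[0,\bar z]$. Suppose it is nonempty, with right endpoint $s_t$. By \eqref{eq:derivative}, \eqref{eq:density}, and Fubini's theorem,
\begin{align*}
T\Pr(g_t\in C_u,\ v_t\notin C_u)
&=\int_0^{s_t}-F_t'(s)\bigl(\Pr(z\le s)+w_u\bigr)\,ds\\
&=\E\bigl[(F_t(z)-F_t(s_t))\one[z\le s_t]\bigr]+w_u\bigl(F_t(0)-F_t(s_t)\bigr).
\end{align*}
Drop the terms containing $F_t(s_t)\ge0$ and sum over $t$. Only near steps occur, so
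\begin{equation}
T\,\E[\out_u]\le\E\Bigl[\sum_{t:g_t\in C_u}F_t\Bigr]+w_u\Phi_u(0).
\label{eq:parts}
\end{equation}

\emph{Step 3: the boundary term.} Summing \eqref{eq:derivative} over the near steps gives $-\Phi_u'=T(\net_u+\far_u)$. Thus, for every $z$,
\[
\Phi_u(0)\le\Phi_u(z)+T\int_0^{\bar z}\bigl(\net_u^+(s)+\far_u(s)\bigr)\,ds.
\]
Average over $z$ and multiply by $w_u$. The density of $z$ is at least $w_u$ throughout $[0,\bar z]$, so \eqref{eq:parts} becomes
\begin{equation}
T\,\E[\out_u]\le\E\Bigl[\sum_{t:g_t\in C_u}F_t+w_u\Phi_u\Bigr]+T\,\E[\net_u^++\far_u].
\label{eq:center}
\end{equation}
This remains true after averaging over the other offsets.

\emph{Step 4: summing over centers.} The left sides of \eqref{eq:center} add up to $Tn_j$. Each origin lies in one cell, and Lemma~\ref{lem:scale}(c) gives $\sum_uw_u\Phi_u\le\sum_tF_t$. By \eqref{eq:budget}, the first terms on the right add up to at most $4\Psi_k$.

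A step is counted in $\far_u$ for at most one $u$. For such a step $\rho_j(g_t,v_t)>17-3$, so $d(g_t,v_t)>7\cdot2^{j+1}$. If $j<e_k$, then $g_t$ and $v_t$ lie in different cells at scale $j+1$. If $j=e_k$, no such step exists, because $g_t$ and $v_t$ share a region of rank $k$. Hence $\sum_u\E[\far_u]\le n_{j+1}$.

Finally, write
\[
\net_u=\bigl(|\{t:g_t\in C_u\}|-c(C_u)\bigr)+\bigl(c(C_u)-|\{t:v_t\in C_u\}|\bigr).
\]
The first difference is at most the number of requests that the reference assignment sends out of $C_u$. That assignment does not depend on the offsets of block $k$. By Lemma~\ref{lem:scale}(d), and since $T\gamma_j\le\Gamma_k$ and $T\le\Pi_k$, these numbers have expected sum at most $4\Psi_k/T$. The second difference is the capacity that the block leaves unused in $C_u$. There are at least $c(G)$ requests, so the total unused capacity is at most the number of overflows, which is at most $2\Psi_k/T$ by \eqref{eq:budget}. Thus $\sum_u\E[\net_u^+]\le6\Psi_k/T$, and \eqref{eq:recursion} follows.
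\end{proof}

\subsection{Bounding the label cost of a block}

\begin{lemma}[Cost of one block]\label{lem:block}
Under the conditioning of Section~\ref{sec:cross}, the expected total cost of the labels issued by block $k$ is at most
\[
\Psi_k\Bigl(728\sum_{j\in J_k}\frac{2^j}{T_j}+350\,\ell\,\frac{2^{a_k}}{T_{a_k}}\,\one[k>1]\Bigr).
\]
\end{lemma}
\begin{proof}
A label issued by rule 1 contains $g_t$, so it costs at most $14\ell\,2^{e_k}$. By \eqref{eq:budget} and \eqref{eq:geometric}, there are at most $2\Psi_k/(\ell T_{e_k})$ of them. Their total cost is at most $28\,\Psi_k2^{e_k}/T_{e_k}$.

Now consider a label issued by rule 2. If $v_t\in\cP_{k-1}(g_t)$, then $k=1$ and the label is $\{g_t\}$, which costs nothing. Otherwise $g_t$ and $v_t$ lie in different cells at scale $a_k$. Let $j$ be the largest scale of $J_k$ that separates them. They share a cell at scale $j+1$ if $j<e_k$, and they share a region of rank $k$ in any case. So
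\[
d(g_t,R_t)\le d(g_t,v_t)\le14\cdot2^j.
\]
By Lemma~\ref{lem:cross}, these distances have expected sum at most
\[
\sum_{j\in J_k}14\cdot2^jn_j\le700\,\Psi_k\sum_{j\in J_k}\frac{2^j}{T_j}.
\]
The terms $\ell\diam(R_t)$ vanish if $k=1$. For $k>1$, their expected sum is at most $7\ell\,2^{a_k}n_{a_k}\le350\,\ell\,\Psi_k2^{a_k}/T_{a_k}$.
\end{proof}

\subsection{Averaging over the phase and completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:tau} and $\ell\le B^2$, the bound of Lemma~\ref{lem:block} is $O(B)\Psi_k$. Therefore
\begin{equation}
\sum_t\E[L_t]\le O(B)\sum_k\E[\Psi_k].
\label{eq:labels}
\end{equation}

Fix the phase. If $h_t\notin\cP_k(g_t)$, then $g_t$ and $h_t$ lie in different cells at scale $a_i$ for some $i>k$. By Lemma~\ref{lem:scale}(d), this has probability at most $4\sum_{i>k}\gamma_{a_i}(g_t,h_t)$. From \eqref{eq:geometric} and \eqref{eq:tau} we have $\Pi_k\le5\ell\cdot(3/B)\,2^{e_k}\le15B\,2^{e_k}$, and so
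\[
\sum_{k<i}\Pi_k\le15B\,2^{a_i}\le45\,T_{a_i}.
\]
Substituting in \eqref{eq:psi} and exchanging the sums over $k$ and $i$ gives
\[
\sum_k\E[\Psi_k\mid\sigma]\le(1+4\cdot45)\sum_t\sum_{j\in\Z}T_j\gamma_j(g_t,h_t).
\]

The position of a fixed scale in its block is uniform, so $\E[T_j]\le6\cdot2^j$ by \eqref{eq:tau}. The functions $\gamma_j$ do not depend on the phase. Lemma~\ref{lem:sum} and \eqref{eq:origins} now give $\sum_k\E[\Psi_k]\le O(\ell)\OPT$. With \eqref{eq:labels} and Lemma~\ref{lem:cars}, we obtain
\begin{equation}
\sum_t\E[d(g_t,y_t)]\le O(B\ell)\OPT=O(\log^{3/2}m)\OPT.
\label{eq:final}
\end{equation}
Moving the requests to their origins adds at most $\OPT$.

For the variant with one block and $T_j=2^j$, note that Lemmas~\ref{lem:cross} and~\ref{lem:block} use neither the length of a block nor \eqref{eq:tau}. The bounds \eqref{eq:geometric} and \eqref{eq:costs} and the diameter bounds still hold. Here $K=1$ and $\cP_1=\{G\}$, so $\Psi_1\le68\,\ell\OPT$ by Lemma~\ref{lem:sum} and \eqref{eq:origins}. Lemma~\ref{lem:block} bounds the expected label cost by $728\,|J_1|\,\Psi_1$, and $|J_1|=O(\log2\Lambda)$.
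\end{proof}

\subsection{Deterministic algorithms}

We place no limit on running time here; the first algorithm evaluates probabilities exactly.

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
For garages $g,v$, let $P(g,v)$ be the expected number of requests so far that have origin $g$ and are assigned to $v$ by the randomized algorithm. This number is determined by the input so far and never decreases. Keep integer counters $M(g,v)$, initially zero.

When a request with origin $g$ arrives, update $P$ and choose a garage $v$ with $M(g,v)<P(g,v)$. One exists because at this moment $\sum_vP(g,v)=1+\sum_vM(g,v)$. Increment $M(g,v)$ and call $v$ the \emph{target} of the request. At all times $M(g,v)<P(g,v)+1$ and $\sum_gP(g,v)\le c(v)$. So fewer than $c(v)+m$ requests have target $v$.

The first $c(v)$ requests with target $v$ get the label $\{v\}$, of rank $0$. All other requests get the label $G$, of rank $1$, and a fixed list. Condition \eqref{eq:hall} holds, so we may run the virtual cars as in Lemma~\ref{lem:cars}. Cars of rank $0$ are never evicted, and together they travel at most
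\[
\sum_{g,v}M(g,v)\,d(g,v)\le\sum_{g,v}P(g,v)\,d(g,v)+m^2\diam(G).
\]
The last sum is bounded by \eqref{eq:final}. There are fewer than $m^2$ cars of rank $1$. Each only advances along its list, so it travels at most $m\diam(G)$. Adding $\sum_td(x_t,g_t)\le\OPT$ completes the proof.
\end{proof}

The factor in Theorem~\ref{thm:additive} cannot be lowered below $\ln m$, for any additive term independent of the capacities. This follows from the standard example. Take $m$ garages of capacity $c$ at mutual distance $1$, and issue $2c$ requests at one of them. While $i\ge2$ garages have seen no request, they hold at least $c$ cars between them. Issue $c$ requests at the fullest of these; at least $c/i$ must go elsewhere. In the end $\OPT=c$ and $\ALG\ge c\sum_{i=1}^{m-1}1/i\ge c\ln m$, with $c$ arbitrarily large.

The last proof uses $m$ fixed price functions, and uses them only in the analysis.

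\begin{proof}[Proof of Theorem~\ref{thm:strict}]
Write $d(A)$ for the total distance of an assignment $A$ of the original requests. The algorithm keeps an auxiliary assignment $A_t$ of $x_1,\dots,x_t$ with the same occupancies as its actual assignment. On request $x_t$, it chooses a garage $y_t$ with a free space, together with such an $A_t$, so as to minimize $d(A_t)+d(x_t,y_t)$. This is the work function rule.

For $g\in G$, define the costs
\[
\kappa^g(x,v)=d(x,v)+d(g,v)-d(g,x).
\]
They satisfy $0\le\kappa^g(x,v)\le2d(x,v)$ and $\kappa^g(x,g)=0$. Let $W^g_t$ be the least $\kappa^g$-cost of assigning the first $t$ requests, and put $F^g_t=W^g_t-W^g_{t-1}\ge0$. The assignment $t\mapsto h_t$ shows that
\[
\sum_{g\in G}\sum_tF^g_t=\sum_{g\in G}W^g_N\le\sum_t\sum_{g\ne h_t}2d(x_t,h_t)=2(m-1)\OPT.
\]

Fix $t$ and let $g=h_t$. Apply Lemma~\ref{lem:exchange} to $A=A_{t-1}$ and a $\kappa^g$-optimal assignment $A'$ of the first $t$ requests. Let $v$ be the garage at which $\tilde A$ has the extra unit. Then
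\[
d(\tilde A)-d(A_{t-1})+d(g,v)-d(g,x_t)
=\kappa^g(\tilde A)-\kappa^g(A_{t-1})
=\kappa^g(A')-\kappa^g(\tilde A')\le F^g_t.
\]
The algorithm could have chosen $v$ and $\tilde A$. Since $d(x_t,v)\le d(x_t,g)+d(g,v)$, it follows that
\[
d(A_t)-d(A_{t-1})+d(x_t,y_t)\le F^{h_t}_t+2d(x_t,h_t).
\]
Summing over $t$ gives $d(A_N)+\ALG\le2(m-1)\OPT+2\OPT$. As $d(A_N)\ge\OPT$, the theorem follows.
\end{proof}

\section{AI methodology}

An AI system, asked to improve the main theorem of \cite{j26}, developed the algorithms and proofs and wrote this text. The proofs have not been checked by a human referee or a proof assistant.

\end{document}
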